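\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\uloc}{\mathrm{uloc}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\avg}[2]{\langle#1\rangle_{#2}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[KdV with arbitrary bounded backgrounds]{Global well-posedness for KdV with arbitrary bounded backgrounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Schwartz flow of the Korteweg--de Vries equation on the line has a unique continuous extension, global in time, to initial data in $H^s_{\uloc}(\R)+H^{-1}(\R)$ for every $s>-\frac12$. This class contains every bounded measurable function. Continuity is measured locally in space, through the diagonal Green's function, and in this sense the result fails at $s=-\frac12$.

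Data in $H^2_{\uloc}(\R)$ yield global bounded solutions. If $V(0)$ lies in $H^3_{\uloc}(\R)$, or in $H^s(\R/\Z)$ with $s>\frac32$, then perturbations in $H^{-1}(\R)$ remain in $H^{-1}(\R)$ and depend continuously on the data in that norm. This removes the admissibility hypothesis from a theorem of Laurens.
\end{abstract}

\maketitle

\section{Introduction}

The Korteweg--de Vries (KdV) equation
\begin{equation}\label{kdv}
\frac{d}{dt}u=-u'''+6uu'
\end{equation}
is a model for long waves in shallow water. Here $u$ is real and primes are derivatives in $x$. For decaying or periodic waves, its Cauchy problem is settled in the Sobolev scale. A long line of work, including \cite{BS,Bourgain}, led to global well-posedness in $H^{-1}(\R/\Z)$ \cite{KT} and in $H^{-1}(\R)$ \cite{KV}, and neither exponent can be lowered.

Bores, perturbed wave trains, and almost periodic profiles belong to neither setting. For such data the usual conserved quantities are infinite. High frequencies also travel arbitrarily fast, so waves from far away can focus at a single point.

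Laurens \cite{Laurens} treated data of the form $V(0)+q(0)$ with $q(0)\in H^{-1}(\R)$. He proved that $q=u-V$ is given by a jointly continuous map $\R\times H^{-1}(\R)\to H^{-1}(\R)$, provided that the background $V$ is \emph{admissible}. This means that $V$ is a global solution, bounded in $W^{2,\infty}$ on bounded time intervals, and that the evolutions of $V(0)$ under the $H_\kappa$ flows of \cite{KV} stay bounded in $W^{4,\infty}$ and converge to $V$ in a uniform manner. These conditions were verified for $V(0)\in H^5(\R/\Z)$ in \cite{Laurens} and for smooth steps in \cite{Tide}.

The aim of this paper is to dispense with all such conditions. We do not assume that a background solution exists, and we allow $V(0)$ to be any bounded function, or even a distribution.

\begin{dfn}
Fix a nonzero $\chi\in C_c^\infty(\R)$ and let $\norm{f}_{H^s_{\uloc}}=\sup_y\norm{\chi(\cdot-y)f}_{H^s}$. Set
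\[
Y^s:=H^s_{\uloc}(\R)+H^{-1}(\R).
\]
We say that $f_n\to f$ \emph{boundedly in $Y^s$} if $\sup_n\norm{f_n}_{Y^s}<\infty$ and $f_n\to f$ in $H^{-1}_{\loc}$.
\end{dfn}

Every element of $Y^s$ is such a limit of Schwartz functions, and Schwartz data have global Schwartz solutions. At this regularity $u^2$ has no meaning. As in \cite{KV,KMV}, we follow the solution through the diagonal Green's function $g(x;\kappa,u)$ of $-\partial^2+u+\kappa^2$. For Schwartz solutions, $p=2\kappa g$ obeys the closed equation
\begin{equation}\label{peq}
\frac{d}{dt}p=-p'''+\Big[\frac{3(p')^2}{2p}-6\kappa^2\frac{(p-1)^2}{p}\Big]' .
\end{equation}

\begin{thm}[Global well-posedness]\label{main}
Fix $-\frac12<s\le0$ and $u(0)\in Y^s$. There is a unique $u\in L^1_{\loc}(\R_t;H^{-1}_{\loc})$ with the following properties. If $u_n$ are Schwartz solutions of \eqref{kdv} and $u_n(0)\to u(0)$ boundedly in $Y^s$, then:
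\begin{enumerate}
\item[(i)] $u_n\to u$ in $L^1_{\loc}(\R_t;H^{-1}_{\loc})$.
\item[(ii)] For each $T>0$ and all sufficiently large $\kappa$, the functions $p(x;\kappa,u_n(t))$ converge locally uniformly on $[-T,T]\times\R$ to a positive continuous function $p(t,x)$. It satisfies $p'\in L^2_{\loc}$ and solves \eqref{peq} in the sense of distributions. For $t=0$ and for almost every $t$, it equals $p(x;\kappa,u(t))$.
\end{enumerate}
Moreover, bounded convergence of initial data in $Y^s$ implies convergence of $u$ and $p$ in these topologies.
\end{thm}

In particular, this applies to all of $L^\infty(\R)+H^{-1}(\R)$, and so to all almost periodic data. The range of $s$ is optimal for this statement:

\begin{thm}[Failure at the endpoint]\label{sharp}
There are Schwartz solutions $u_n$ whose initial data are bounded in $H^{-1/2}_{\uloc}$ and convergent in $H^{-1}_{\loc}$, but such that for every $\kappa>0$ no subsequence of $p(x;\kappa,u_n(1))$ converges uniformly near $x=0$.
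\end{thm}

With two derivatives the solution is an ordinary one.

\begin{thm}[Bounded solutions]\label{bounded}
Let $k\in\{2,3\}$ and $u(0)\in H^k_{\uloc}$. For all $T>0$ and $0<\gamma<\frac12$, the solution $u(t)$ is bounded in the H\"older space $C_b^{k-2+\gamma}(\R)$ uniformly for $|t|\le T$. It solves \eqref{kdv} in the sense of distributions, and it is the only bounded solution with this initial data.
\end{thm}

The last assertion comes from the theorem of Chapouto, Killip, and Vi\c{s}an \cite{CKV}: two bounded, weak-$*$ continuous distributional solutions that agree at one time agree at all times.

With three derivatives we obtain the full conclusion of \cite{Laurens}.

\begin{thm}[$H^{-1}(\R)$ perturbations]\label{pert}
Suppose that $V(0)\in H^3_{\uloc}(\R)$, or that $V(0)\in H^s(\R/\Z)$ for some $s>\frac32$. Let $V$ be the corresponding solution. Then the solution with data $V(0)+q(0)$, $q(0)\in H^{-1}(\R)$, has the form $V(t)+q(t)$, and the map $(t,q(0))\mapsto q(t)$ is jointly continuous from $\R\times H^{-1}(\R)$ to $H^{-1}(\R)$.
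\end{thm}

Every admissible wave has $V(0)\in W^{4,\infty}\subset H^3_{\uloc}$, so Theorem~\ref{pert} contains the main theorem of \cite{Laurens}. The solutions are the same. Indeed, both are bounded when $q(0)\in H^3$, so they agree by \cite{CKV}, and both depend continuously on $q(0)$.

Two questions are left open. We do not claim that the exponents $3$ and $\frac32$ in Theorem~\ref{pert} are optimal. Also, uniqueness in Theorem~\ref{main} is that of the continuous extension, as in \cite{KV,Laurens}. We do not prove uniqueness among all solutions of the evolution equations for $g$. For $C_tH^{-1}(\R)$ solutions that problem was recently solved by Ouyang \cite{Ouyang}.

Earlier global results without decay or periodicity need either special structure or many derivatives. Certain almost periodic data were treated by inverse spectral methods in \cite{DG,BDGL}, and white noise was treated in \cite{KMV} using invariance of the measure. Kotani \cite{Kotani} constructed the flow for smooth ergodic potentials. According to Kong, Kotani, and Zhang \cite{KKZ}, Zhang extended this to $C^n_b(\R)$ for sufficiently large $n$. The paper \cite{KKZ} also allows some potentials that are unbounded below; for bounded data its hypotheses call for at least twelve derivatives. Rough quasi-periodic data have been handled locally in time \cite{Tsugawa,Schippa}, and Palacios \cite{Palacios} studied more regular perturbations of a given bounded background. For the defocusing cubic NLS, Klaus \cite{Klaus} proved global well-posedness in $M^{\infty,1}(\R)$. The lack of a priori bounds for bounded KdV data, and the danger of focusing, are emphasized in \cite{CKV}.

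Our argument does not use commuting flows. Its first ingredient is an a priori estimate for the nonnegative conserved density $\sigma=p+p^{-1}-2$. This is the density used to compare two solutions in \cite{CKV}, with one of them set to zero. At energy $-\kappa^2$ it sees frequencies up to about $\kappa$, and these travel a distance of about $\kappa^2$. We therefore integrate it over intervals of that length. The flux involves higher frequencies, but it is controlled by local smoothing at a larger energy parameter. This gives a recursion in $\kappa$ that can be summed. The resulting bound is subcritical exactly when $s>-\frac12$.

The second ingredient is complex analysis. From two limits of Schwartz solutions with the same data we build an entire function of the energy, and we show that it vanishes. This is modeled on Bennewitz's proof of the Borg--Marchenko theorem \cite{Bennewitz}. The same entire functions give Theorem~\ref{bounded}. There we use the contour of Kotani \cite{Kotani}, asymptotics of the Weyl functions along it as in \cite{KKZ}, and a $\bar\partial$ argument in the manner of \cite{MM}. The proof of Theorem~\ref{pert} combines a Miura version of the growth estimate in \cite{Laurens} with local smoothing \cite{BK} and the compactness strategy of \cite{HKV}.

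The paper is arranged as follows. Section~\ref{s:green} collects identities and estimates for the Green's function, and Section~\ref{s:apriori} proves the a priori estimate. Theorems~\ref{main} and~\ref{bounded} are proved in Sections~\ref{s:wp} and~\ref{s:bounded}. Section~\ref{s:pert} proves Theorem~\ref{pert} for $H^3_{\uloc}$ backgrounds, and Section~\ref{s:per} treats periodic ones. Section~\ref{s:sharp} contains the example behind Theorem~\ref{sharp}.

\section{Diagonal Green's function}\label{s:green}

Since $Y^0\subset Y^s$ for $s<0$, we assume that $-\frac12<s<0$ and write
\[
\theta:=-2s\in(0,1).
\]
We use the notation
\begin{gather*}
R_0(K)=(-\partial^2+K^2)^{-1},\qquad \avg{f}{K}=\big(Ke^{-K|\cdot|/8}\big)*f,\\
\omega_\ell(x)=\tfrac1{\pi\ell}\operatorname{sech}\big(\tfrac x\ell\big),\qquad \Omega_\ell(x)=\int_{-\infty}^x\omega_\ell,\qquad \Sigma=\{\kappa\in\C:\Re\kappa\ge|\kappa|/3\}.
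\end{gather*}
For $1\le\ell\le\ell'$ and $K\ge16$ we have
\begin{equation}\label{weights}
|\omega_\ell^{(j)}|\lesssim_j\ell^{-j}\omega_\ell,\quad \ell\omega_\ell\le\ell'\omega_{\ell'},\quad |\Omega_\ell-1_{x>0}|\lesssim\ell\omega_\ell,\quad \avg{\omega_\ell}{K}\lesssim\omega_\ell .
\end{equation}

Let $u$ be Schwartz and $\Re\kappa>0$. Let $\psi_\pm\sim e^{\mp\kappa x}$, $x\to\pm\infty$, be the Jost solutions of $\psi''=(u+\kappa^2)\psi$. The Weyl functions $m_\pm=\psi_\pm'/\psi_\pm$ solve
\begin{equation}\label{ric}
m'+m^2=u+\kappa^2,
\end{equation}
and $g=1/(m_--m_+)$. Put
\[
p=2\kappa g,\qquad h=\log p,\qquad \sigma=p+p^{-1}-2=(p-1)^2/p .
\]
A subscript on these quantities indicates the energy parameter. Since $h'=m_++m_-$, we have
\begin{equation}\label{recover}
m_\pm=\tfrac12h'\mp\tfrac\kappa p,\qquad u=\tfrac12h''+\tfrac14(h')^2+\kappa^2(p^{-2}-1).
\end{equation}

We will use some classical asymptotics, whose constants depend on Schwartz norms of $u$. As $|\kappa|\to\infty$, we have $e^{\pm\kappa x}\psi_\pm\to1$ and $m_\pm=\mp\kappa+O(1)$ uniformly in $x$. As $\kappa\to+\infty$, we have $p=1-u/(2\kappa^2)+O(\kappa^{-4})$ in $H^1$. These facts enter only qualitatively.

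If $u(t)$ solves KdV, then the Lax equations
\begin{equation}\label{lax}
\psi''=(u+\kappa^2)\psi,\qquad \partial_t\psi=(2u-4\kappa^2)\psi'-u'\psi
\end{equation}
are compatible, and $e^{\pm4\kappa^3t}\psi_\pm$ solve them. The spectrum of $-\partial^2+u(t)$ does not depend on $t$. The next lemma rearranges identities from \cite{KV}.

\begin{lem}
For Schwartz solutions, \eqref{peq} holds, and
\begin{align}
(\partial_t+\partial^3)\tfrac1p&=Q', & Q&=\tfrac3{2p}(h')^2+2\kappa^2\sigma(p^{-2}+2p^{-1}),\label{Q}\\
(\partial_t+\partial^3)\sigma&=J', & J&=\tfrac32(p+p^{-1})(h')^2+2\kappa^2\sigma(p^{-2}+2p^{-1}-3).\label{J}
\end{align}
Moreover,
\begin{equation}\label{dkappa}
\partial_\kappa\big[\kappa^2(p^{-1}-1)\big]=\kappa\sigma-\tfrac14(p\,\partial_\kappa h')' .
\end{equation}
\end{lem}

\begin{proof}
The function $p$ is a time-independent multiple of $\psi_+\psi_-$. Hence $\partial_tp=(2u-4\kappa^2)p'-2u'p$ and $p'''=4(u+\kappa^2)p'+2u'p$. It follows that
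\[
\partial_tp+p'''=6up',\qquad \partial_t\tfrac1p=\big[(2u-4\kappa^2)/p\big]' .
\]
By \eqref{recover},
\begin{equation}\label{flux}
6up'=\big[\tfrac32p(h')^2-6\kappa^2\sigma\big]',\qquad (2u-4\kappa^2)/p=Q-(1/p)''-4\kappa^2 .
\end{equation}
This gives \eqref{peq} and \eqref{Q}, whose sum is \eqref{J}.

The functions $n_\pm=\partial_\kappa m_\pm$ solve $n'+2mn=2\kappa$. Therefore
\[
[g(n_++n_-)]'=4\kappa g-(n_--n_+)=2p-\partial_\kappa(2\kappa/p).
\]
This is equivalent to \eqref{dkappa}.
\end{proof}

Our first estimate concerns the initial data. For $K\ge1$ write
\[
u=a_K'+Kb_K,\qquad a_K=-(R_0(K)u)',\qquad b_K=KR_0(K)u .
\]

\begin{lem}[Initial data]\label{data}
Let $B\ge1$, and let $u$ be Schwartz with $\norm{u}_{Y^s}\le B$. Let $\kappa\in\Sigma$ and $K=|\kappa|\ge CB^2$, where $C$ is a large constant. Then
\begin{gather}
|p_\kappa-1|\lesssim BK^{-1/2},\qquad |m_\pm(\kappa)-a_1|\lesssim K,\label{data1}\\
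\ell\norm{\omega_\ell*\sigma_K}_{L^\infty}\lesssim B^2K^{-2}(1+\ell K^{\theta-2})\quad\text{for }\ell\ge1.\label{data2}
\end{gather}
If a sequence of such potentials converges in $H^{-1}_{\loc}$, then $m_\pm(\kappa)-a_1$ and $p_\kappa$ converge locally uniformly, and $h_\kappa'$ converges in $L^2_{\loc}$.
\end{lem}

\begin{proof}
Let $\rho=a_K^2+b_K^2$. We claim that for intervals $I$ with $|I|\ge1$,
\begin{equation}\label{rho}
\int_I\rho\lesssim B^2(1+|I|K^{\theta-2}).
\end{equation}
By Plancherel, the $H^{-1}$ part of $u$ contributes $O(B^2)$ on the whole line. Cut the $H^s_{\uloc}$ part into pieces supported at unit scale. Each piece contributes $O(BK^{-1-s})$ to $(a_K,b_K)$ in $L^2$, with exponentially small tails. This proves \eqref{rho}. In particular $\avg{\rho}{K}\lesssim B^2K$.

Write $m_\pm=\mp\kappa+a_K+e_\pm$. By \eqref{ric},
\[
e_-'+(2\kappa+2a_K+e_-)e_-=Kb_K-2\kappa a_K-a_K^2,\qquad e_-(-\infty)=0 .
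\]
By \eqref{rho}, $2\int_y^x|a_K|\le1+K(x-y)/4$. So as long as $|e_-|\le K/6$, the integrating factor is $O(e^{-K(x-y)/4})$, and
\[
|e_-|\lesssim\avg{\rho}{K}^{1/2}+K^{-1}\avg{\rho}{K}\lesssim\avg{\rho}{K}^{1/2}\lesssim BK^{1/2}.
\]
By continuity this holds on all of $\R$. The same is true of $e_+$, by reflection. Now
\[
p^{-1}-1=\frac{e_--e_+}{2\kappa},\qquad a_K-a_1=(1-K^2)R_0(K)a_1=O(BK^{1/2}).
\]
This gives \eqref{data1} and $\sigma_K\lesssim K^{-2}\avg{\rho}{K}$. Then \eqref{data2} follows from \eqref{rho}.

For two potentials $u$ and $\tilde u$, the function $d=(m_--a_1)-(\tilde m_--\tilde a_1)$ solves
\[
d'+(m_-+\tilde m_-)d=(b_1-\tilde b_1)-(m_-+\tilde m_-)(a_1-\tilde a_1).
\]
The integrating factor decays exponentially. Along the sequence, $a_1$ and $b_1$ are bounded in $L^2_{\uloc}$ and converge in $L^2_{\loc}$, and $m_-$ is bounded in $L^2_{\uloc}$. So the right side is bounded in $L^1_{\uloc}$ and tends to zero in $L^1_{\loc}$. Hence $d\to0$ locally uniformly. We argue similarly for $m_+$.
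\end{proof}

At later times we will not control $u$ in $H^{-1}_{\loc}$. The next lemma compares different energies using only a uniform bound on $p$.

\begin{lem}[Change of energy]\label{change}
Given $A\ge2$, there is $\eps\in(0,\frac12]$ with the following property. Let $K>0$, let $-K^2$ lie below the spectrum, and suppose that $\norm{p_K-1}_{L^\infty}\le\eps$. If $K/2\le|\kappa|\le AK$ and $\Re\kappa\ge K/8$, then $m_\pm(\kappa)$ are finite and
\begin{equation}\label{ch}
|h_\kappa-h_K|+K^{-1}|h_\kappa'-h_K'|\lesssim_A\avg{\sigma_K}{K}^{1/2}.
\end{equation}
Moreover, $p_K(h_\kappa'-h_K')$ has Lipschitz constant $O_A(K^2)$.
\end{lem}

\begin{proof}
Write $p=p_K$, and define $\eta_\pm$ by $m_\pm(\kappa)=\frac12h_K'\mp(\kappa+\eta_\pm)/p$. Substituting into \eqref{ric} and using \eqref{recover} at energy $K$, we get
\[
\mp\eta_\pm'+\frac{2\kappa+\eta_\pm}{p}\,\eta_\pm=(\kappa^2-K^2)(p-p^{-1}),\qquad \eta_\pm(\pm\infty)=0 .
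\]
As long as $|\eta_\pm|\le K/16$, the coefficient of $\eta_\pm$ has real part at least $K/8$. Thus
\[
|\eta_\pm|\lesssim_AK\avg{|p-1|}{K}\lesssim K\avg{\sigma_K}{K}^{1/2}\lesssim\eps K .
\]
For small $\eps$ this holds everywhere by continuity. The equation then gives $|\eta_\pm'|\lesssim_AK^2$. The lemma follows because
\[
\frac{p_K}{p_\kappa}=1+\frac{\eta_-+\eta_+}{2\kappa},\qquad h_\kappa'-h_K'=\frac{\eta_--\eta_+}{p_K}.\qedhere
\]
\end{proof}

\section{A priori estimates}\label{s:apriori}

Let $u$ be a Schwartz solution, let $I\ni0$ be a compact time interval, and let $L\ge1$. For real $\kappa$, we set $\ell_\kappa=L\kappa^2$ and
\begin{gather*}
M_\kappa(t)=\ell_\kappa\norm{\omega_{\ell_\kappa}*\sigma_\kappa(t)}_{L^\infty},\qquad M_\kappa=\sup_{t\in I}M_\kappa(t),\\
F_\kappa=\Big\lVert\omega_{\ell_\kappa}*\int_I(h_\kappa')^2\,dt\Big\rVert_{L^\infty}.
\end{gather*}
Thus $M_\kappa$ measures the mass in an interval of length $\ell_\kappa$, and $F_\kappa$ measures the average flux through such an interval.

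\begin{prop}\label{apriori}
There are absolute constants $A\ge2$ and $C_0$ so that the following holds, with $\eps$ given by Lemma~\ref{change}. Let $B,T\ge1$, $L=C_0T$, and $I=[-T,T]$. There is $\kappa_0=\kappa_0(s,B,T)$ such that every Schwartz solution with $\norm{u(0)}_{Y^s}\le B$ obeys
\begin{equation}\label{ap}
M_\kappa+F_\kappa\lesssim_sB^2T\kappa^{\theta-2},\qquad \sup_{t\in I}\norm{h_\kappa(t)}_{L^\infty}\lesssim_sBT^{1/2}\kappa^{(\theta-1)/2},
\end{equation}
and $\sup_{t\in I}\norm{p_\kappa(t)-1}_{L^\infty}\le\eps$, for all $\kappa\ge\kappa_0$.
\end{prop}

\begin{proof}
We will choose $A$, then $C_0$, and then $\kappa_0\ge16$. By Lemma~\ref{data}, for large $\kappa_0$ there is no spectrum in $(-\infty,-\kappa_0^2]$, and $\norm{p_\kappa(0)-1}_{L^\infty}\le\eps/2$ for $\kappa\ge\kappa_0$. The spectrum is conserved, so $p_\kappa(t)$ is defined and positive at all times. Also, $\sup_{\kappa\ge\kappa_0}\norm{p_\kappa(t)-1}_{L^\infty}$ is continuous in $t$. It therefore suffices to prove \eqref{ap} on $I=[-\tau,\tau]$, $\tau\le T$, assuming that this supremum is at most $\eps$ on $I$. Indeed, since $\theta<1$, \eqref{ap} improves this to $\eps/2$ when $\kappa_0$ is large.

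Under this assumption,
\begin{equation}\label{Jbd}
3(h_\kappa')^2-C\kappa^2\sigma_\kappa\le J_\kappa\le4(h_\kappa')^2+C\kappa^2\sigma_\kappa .
\end{equation}
Here and below $C$ is an absolute constant, while $C_A$ may depend on $A$. By \eqref{J},
\begin{equation}\label{test}
\frac{d}{dt}\int\sigma\phi\,dx=\int\big(\sigma\phi'''-J\phi'\big)\,dx .
\end{equation}
Taking $\phi$ to be any translate of $\ell_\kappa\omega_{\ell_\kappa}$, we obtain
\begin{equation}\label{step1}
M_\kappa\le M_\kappa(0)+CF_\kappa+C\tfrac TLM_\kappa .
\end{equation}

To estimate $F_\kappa$, let $K=A\kappa$. By Lemma~\ref{change},
\begin{equation}\label{step2}
(h_\kappa')^2\le2(h_K')^2+C_A\kappa^2\avg{\sigma_\kappa}{\kappa}.
\end{equation}
The last term contributes at most $C_A\frac TLM_\kappa$ to $F_\kappa$. For the first term we apply \eqref{test} at energy $K$, with $\phi$ a translate of $\Omega_{\ell_\kappa}-\Omega_{\ell_K}$. This compares the flux through the short interval with the flux through the long one. By \eqref{weights}, we have $|\phi|\le C\ell_K\omega_{\ell_K}$ and $\omega_{\ell_\kappa}\le A^2\omega_{\ell_K}$, up to the same translation. Hence \eqref{Jbd} yields
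\begin{equation}\label{step3}
3\,\Big\lVert\omega_{\ell_\kappa}*\int_I(h_K')^2\,dt\Big\rVert_{L^\infty}\le4F_K+CM_K+CA^2\tfrac TLM_K .
\end{equation}
All quantities here are finite. If $C_0=L/T$ is large in terms of $A$, then \eqref{step1}--\eqref{step3} combine to give
\begin{equation}\label{rec}
M_\kappa+F_\kappa\le C_1\big(M_\kappa(0)+M_{A\kappa}+F_{A\kappa}\big),
\end{equation}
where $C_1\ge1$ \emph{does not depend on $A$}. We now fix $A=2C_1$.

Since $u$ is Schwartz, $M_K+F_K=O_u(K^{-4})$ as $K\to\infty$. So we may iterate \eqref{rec} indefinitely. By \eqref{data2}, $M_K(0)\lesssim B^2LK^{\theta-2}$. As $C_1A^{\theta-2}\le\frac12$, we conclude that
\[
M_\kappa+F_\kappa\le\sum_{j\ge0}C_1^{j+1}M_{A^j\kappa}(0)\lesssim B^2L\kappa^{\theta-2}.
\]
Finally, \eqref{ch} gives
\[
|h_{A\kappa}-h_\kappa|^2\lesssim\avg{\sigma_\kappa}{\kappa}\lesssim\kappa M_\kappa\lesssim B^2L\kappa^{\theta-1}.
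\]
Since $h_K\to0$ uniformly as $K\to\infty$, summing over $A^j\kappa$ proves the second bound in \eqref{ap}.
\end{proof}

\section{Well-posedness}\label{s:wp}

In this section all Schwartz solutions obey $\norm{u(0)}_{Y^s}\le B$, and $|t|\le T$. Implicit constants may depend on $s$, $B$, and $T$.

For $\kappa\in\Sigma$ with $K=|\kappa|\ge\kappa_0$, Lemma~\ref{change} and Proposition~\ref{apriori} give
\begin{equation}\label{cplx}
\begin{gathered}
|h_\kappa|+|\partial_\kappa h_\kappa'|\lesssim K^{(\theta-1)/2},\qquad |\sigma_\kappa|\lesssim\sigma_K+\avg{\sigma_K}{K},\\
|J_\kappa|+|Q_\kappa|\lesssim(h_K')^2+K^2\big(\sigma_K+\avg{\sigma_K}{K}\big).
\end{gathered}
\end{equation}
The bound on $\partial_\kappa h'_\kappa$ is Cauchy's estimate for $\zeta\mapsto h_\zeta'-h_K'$ on the disk $|\zeta-\kappa|\le K/8$.

Define the phase
\[
\vartheta(t,x;\kappa)=\kappa\int_{-\infty}^x\big(p^{-1}-1\big)(t,y)\,dy-\kappa\int_{-\infty}^0\big(p^{-1}-1\big)(0,y)\,dy .
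\]
By \eqref{Q},
\begin{equation}\label{phase}
\vartheta'=\kappa(p^{-1}-1),\qquad \partial_t\vartheta+\vartheta'''=\kappa Q .
\end{equation}
Let $\Psi_\pm$ be the solutions $e^{\pm4\kappa^3t}\psi_\pm$ of \eqref{lax}, normalized to equal $1$ at $(t,x)=(0,0)$. From \eqref{recover}, \eqref{flux}, and \eqref{phase} we find
\begin{equation}\label{Psi}
\Psi_\pm(t,x)=\sqrt{\frac{p(t,x)}{p(0,0)}}\;e^{\mp(\kappa x-4\kappa^3t+\vartheta(t,x))}.
\end{equation}

\begin{lem}\label{phasebd}
For $\kappa\in\Sigma$ with $|\kappa|\ge\kappa_0$,
\begin{equation}\label{thetabd}
|\vartheta(t,x;\kappa)|\lesssim(1+|x|)\,|\kappa|^{(\theta-1)/2}.
\end{equation}
For real $\kappa\ge\kappa_0$,
\begin{equation}\label{ls}
\sup_y\int_{-T}^T\!\int(h_\kappa')^2\,\omega_1(x-y)\,dx\,dt\lesssim\kappa^{(\theta-3)/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $K=|\kappa|$. When $K=\kappa_0$, the function $\vartheta$ is uniformly Lipschitz in $x$ and vanishes at $(0,0)$. By \eqref{phase}, \eqref{cplx}, and \eqref{ap}, the average $\int\vartheta\,\omega_1\,dx$ changes by $O(1)$ in time. This proves \eqref{thetabd} for $K=\kappa_0$.

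For larger $K$, integrating \eqref{dkappa} in $x$ gives
\[
\partial_\kappa(\kappa\vartheta)=\kappa Z-\tfrac14\big[p\,\partial_\kappa h'\big]^{(t,x)}_{(0,0)},\qquad Z=\int_{-\infty}^x\sigma_\kappa(t)\,dy-\int_{-\infty}^0\sigma_\kappa(0)\,dy .
\]
In $Z$, replace both sharp cutoffs by $1-\Omega_{\ell_K}$. By \eqref{weights} and \eqref{cplx}, the error is $O((1+|x|)M_K)$. By \eqref{test} and \eqref{cplx}, what remains is $O(F_K+M_K)$. Hence $|Z|\lesssim(1+|x|)K^{\theta-2}$, and so
\[
|\partial_\kappa(\kappa\vartheta)|\lesssim(1+|x|)K^{(\theta-1)/2}.
\]
Integrating along a ray proves \eqref{thetabd}.

For real $\kappa$ we have $Q\ge(h')^2$. Integrate the second equation in \eqref{phase} against $\omega_1$ and use \eqref{thetabd}. This gives \eqref{ls} for $y=0$. The general case follows because the hypotheses are translation invariant.
\end{proof}

Next, let $\Phi_1$ and $\Phi_2$ be the solutions of \eqref{lax} with
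\[
(\Phi_1,\Phi_1')=(1,a_1(0)),\qquad(\Phi_2,\Phi_2')=(0,1)\qquad\text{at }(t,x)=(0,0),
\]
where $a_1$ is computed from $u(0)$. They are entire functions of $z=\kappa^2$, and
\begin{equation}\label{PsiPhi}
\Psi_\pm=\Phi_1+\mu_\pm\Phi_2,\qquad \mu_\pm:=m_\pm(0;\kappa,u(0))-a_1(0),\qquad \mu_--\mu_+=\frac{2\kappa}{p(0,0)} .
\end{equation}
Consider the sector
\[
\mathcal W=\{z:|\arg(2\kappa_0^2-z)|<\tfrac\pi4\}.
\]
Every $z\notin\mathcal W$ is the square of some $\kappa$ in the interior of $\Sigma$ with $|\kappa|>\kappa_0$. As $\mathcal W$ has opening $\frac\pi2$, the Phragm\'en--Lindel\"of principle holds there for functions of order less than $2$.

\begin{lem}\label{entire}
For $|x|\le X$ and all $z\in\C$,
\[
|\Phi_1(t,x;z)|+|\Phi_2(t,x;z)|\le\exp\big(C(1+|z|)^{3/2}\big),\qquad C=C(s,B,T,X).
\]
\end{lem}

\begin{proof}
Outside $\mathcal W$, solve \eqref{PsiPhi} for $\Phi_1,\Phi_2$ and use \eqref{data1}, \eqref{Psi}, and \eqref{thetabd}.

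Written as a system for $(\psi,(1+|z|)^{-1/2}\psi')$, the equations \eqref{lax} have coefficients of size $O_u((1+|z|)^{3/2})$. So each $\Phi_j$ has order at most $\frac32$. We may thus apply the Phragm\'en--Lindel\"of principle in $\mathcal W$ to $\Phi_j\exp(-C'(2\kappa_0^2-z)^{3/2})$. Since $\cos\frac{3\pi}8>0$, this function is uniformly bounded on $\partial\mathcal W$ when $C'$ is large.
\end{proof}

\begin{prop}\label{conv}
Let $u_n$ be Schwartz solutions whose initial data converge in $H^{-1}_{\loc}$, and let $\kappa>\kappa_0$ be real. Then $\vartheta$ and $p_\kappa$ converge locally uniformly on $[-T,T]\times\R$, and $h_\kappa'$ converges in $L^2_{\loc}([-T,T]\times\R)$.
\end{prop}

\begin{proof}
Take any two subsequences and any bounded sequence of points $(t_j,x_j)$. Evaluate $\Phi_1,\Phi_2,\vartheta,p$ at $(t_j,x_j)$ for the $j$th term of each subsequence. By Montel's theorem we may assume that all of these converge as analytic functions of the energy parameter. Denote the limits by $\Phi_1,\Phi_2,\vartheta,p$ and $\tilde\Phi_1,\tilde\Phi_2,\tilde\vartheta,\tilde p$. By Lemma~\ref{data}, the limits of $\mu_\pm$ are the same for both subsequences.

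The function $\Xi=\Phi_1\tilde\Phi_2-\Phi_2\tilde\Phi_1$ is entire of order at most $\frac32$, by Lemma~\ref{entire}. In the interior of $\Sigma\cap\{|\kappa|\ge\kappa_0\}$, \eqref{Psi} and \eqref{PsiPhi} give
\[
\Xi(\kappa^2)=\frac{\Psi_+\tilde\Psi_--\Psi_-\tilde\Psi_+}{\mu_--\mu_+}=\frac{\sqrt{p\tilde p}}{\kappa}\,\sinh(\tilde\vartheta-\vartheta).
\]
The exponentially large factors have canceled. By \eqref{thetabd}, $\Xi(z)\to0$ as $z\to\infty$ outside $\mathcal W$. So $\Xi$ is bounded by Phragm\'en--Lindel\"of, and $\Xi\equiv0$ by Liouville. Thus $\tilde\vartheta-\vartheta$ is a constant in $i\pi\Z$, and this constant is zero by \eqref{thetabd}. As the subsequences and points were arbitrary, $\vartheta$ is uniformly Cauchy on compact sets.

For $K=A^j\kappa$, write $h_\kappa=(h_\kappa-h_K)+h_K$. By Lemma~\ref{change}, the first term is Lipschitz in $x$, uniformly in $n$ and $t$. By \eqref{ap}, the second is uniformly small when $j$ is large. So $p_\kappa$ is equicontinuous in $x$. Since $\vartheta'=\kappa(p_\kappa^{-1}-1)$, it follows that $p_\kappa$ converges locally uniformly.

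By the last claim of Lemma~\ref{change}, $h_\kappa'-h_K'$ is also bounded and equicontinuous in $x$. Its primitive converges locally uniformly, so it does too. Finally, \eqref{ls} shows that $h_K'$ is small in $L^2_{\loc}$, uniformly in $n$, when $j$ is large. Hence $h_\kappa'$ is Cauchy in $L^2_{\loc}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $u_n(0)\to u(0)$ boundedly in $Y^s$, and fix $T\ge1$. By Proposition~\ref{conv}, \eqref{recover}, and the embedding $L^1_{\loc}\subset H^{-1}_{\loc}$, the solutions $u_n$ converge in $L^1([-T,T];H^{-1}_{\loc})$. Interlacing two sequences shows that the limits do not depend on the approximation. Proposition~\ref{conv} also lets us pass to the limit in \eqref{peq}.

The identities \eqref{recover} hold in the limit for almost every $t$, and for $t=0$ by Lemma~\ref{data}. At such times, $\sqrt p\,\exp(\mp\kappa\int_0^xp^{-1})$ solve $\psi''=(u(t)+\kappa^2)\psi$, decay exponentially at $\pm\infty$, and have Wronskian $2\kappa$. So $p/2\kappa$ is the diagonal Green's function of $u(t)$.

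For continuous dependence, take a boundedly convergent sequence of data. The topologies involved are metrizable. We may therefore choose Schwartz data, still bounded in $Y^s$, within $1/j$ of the $j$th datum and with $u$ and $p$ within $1/j$ of the $j$th solution. Now apply what has just been proved.
\end{proof}

\section{Bounded solutions}\label{s:bounded}

Fix $k\in\{2,3\}$, $0<\gamma<\frac12$, and $B,T\ge1$. Implicit constants may depend on these.

\begin{prop}\label{reg}
Schwartz solutions with $\norm{u(0)}_{H^k_{\uloc}}\le B$ satisfy
\[
\sup_{|t|\le T}\norm{u(t)}_{C_b^{k-2+\gamma}}\lesssim1 .
\]
\end{prop}

We first need the asymptotics of the initial Weyl functions close to the imaginary axis. Write $f=u(0)$ and $\xi=\Im\kappa$. Let
\[
P(x,\kappa)=\kappa+\frac f{2\kappa}-\frac{f'}{4\kappa^2}+\frac{f''-f^2}{8\kappa^3},
\]
with the last term omitted if $k=2$. Define $m(\kappa)=m_-(0;\kappa,f)$ for $\Re\kappa>0$ and $m(\kappa)=m_+(0;-\kappa,f)$ for $\Re\kappa<0$. Set
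\[
\varrho(\kappa)=|m(\kappa)-P(0,\kappa)|/|\kappa| .
\]

\begin{lem}\label{wkb}
For sufficiently large $|\kappa|$ and $N$, depending only on $B$, we have
\begin{gather}
\varrho(\kappa)\lesssim|\kappa|^{1-k}\ \text{ if }(1+\xi^2)|\Re\kappa|\ge1,\qquad \varrho(\kappa)\lesssim|\kappa|^{-k-3/2}\ \text{ if }\kappa\in\R,\label{wkb1}\\
\int_{N\le|\xi|\le2N}\varrho\Big(\frac{\tau}{1+\xi^2}+i\xi\Big)\,d\xi\lesssim N^{1/2-k}\quad\text{ if }1\le|\tau|\le2 .\label{wkb2}
\end{gather}
\end{lem}

\begin{proof}
By reflection we may assume that $\Re\kappa>0$. The error $E(\kappa)=P'+P^2-f-\kappa^2$ is a polynomial in $1/\kappa$ with no terms of degree less than $k$. Its coefficients are $O(\beta)$, where $\beta=1+|f^{(k)}|$ is bounded in $L^2_{\uloc}$. The difference $D=P(\kappa)-P(-\kappa)$ contains only odd powers of $\kappa$, with bounded real coefficients. Hence
\[
D=2\kappa+O(|\kappa|^{-1}),\qquad \Re D=\big(2+O(|\kappa|^{-2})\big)\Re\kappa .
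\]
By \eqref{ric}, the function $r=(m_--P(\kappa))/(m_--P(-\kappa))$ solves
\begin{equation}\label{req}
r'+Dr=\frac{(1-r)\big(rE(-\kappa)-E(\kappa)\big)}{D},\qquad r(-\infty)=0 .
\end{equation}
As long as $|r|\le\frac12$, this gives
\[
|r(x)|\lesssim|\kappa|^{-k-1}\int_{-\infty}^xe^{-(x-y)\Re\kappa}\beta(y)\,dy\lesssim|\kappa|^{-k-1}\big((\Re\kappa)^{-1}+(\Re\kappa)^{-1/2}\big).
\]
A continuity argument and the relation $m_--P=Dr/(1-r)$ prove \eqref{wkb1}.

For \eqref{wkb2} it suffices to show that $\sup_x\norm{r(x)}_{L^2_\xi}\lesssim N^{-k}$ on the stated curve. In the Duhamel formula for \eqref{req}, the terms containing $r$ contribute $O(N^{1-k})\sup_x\norm{r(x)}_{L^2_\xi}$, which can be absorbed. The remaining term is
\[
-\int_{-\infty}^xe^{-i\int_y^x\Im D}\,G(y,\xi)\,dy,\qquad G=e^{-\int_y^x\Re D}\,\frac{E(y,\kappa)}{D(y,\kappa)} .
\]
On the curve, for $|\xi|\sim N$ and $0\le j\le2$,
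\[
|\partial_\xi^jG|\lesssim N^{-k-1-j}\tilde\beta(y),\qquad \tilde\beta(y):=\beta(y)e^{-c(x-y)/N^2}1_{y<x}.
\]
Also $\partial_\xi\Im D=2+O(N^{-2})$, and $\partial_\xi^j\Im D=O(N^{-1-j})$ for $j=2,3$. Insert a smooth cutoff to $|\xi|\sim N$, expand the square, and integrate by parts twice in $\xi$. The square of the $L^2_\xi$ norm is then bounded by a multiple of
\[
N^{-2k-2}\iint\frac{N\tilde\beta(y)\tilde\beta(y')}{(1+N|y-y'|)^2}\,dy\,dy'\lesssim N^{-2k-2}\norm{\tilde\beta}_{L^2}^2\lesssim N^{-2k}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{reg}]
Fix $|t|\le T$, and evaluate $\Phi_1,\Phi_2$ at $(t,0;\kappa^2)$. Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\chi_1(\kappa)=\chi_0((1+\xi^2)|\Re\kappa|)$. For a large $R$, define on $\C$
\begin{gather*}
\mathcal F(\kappa)=\chi_0(|\kappa|/R)\,e^{4\kappa^3t}\big[\Phi_1+(\tilde m(\kappa)-a_1(0))\Phi_2\big],\\
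\tilde m(\kappa)=P(0,\kappa)+\chi_1(\kappa)\big(m(\kappa)-P(0,\kappa)\big).
\end{gather*}
If $|\kappa|\ge2R$, $\Re\kappa>0$, and $\chi_1=1$, then $\mathcal F(\pm\kappa)=e^{\pm4\kappa^3t}\Psi_\mp(t,0)$. In the region $(1+\xi^2)|\Re\kappa|\le2$ we have $|e^{4\kappa^3t}|\sim1$. There the Jost asymptotics give $\Phi_2=O_u(|\kappa|^{-1})$ and $m-P=O_u(1)$. It follows that $\mathcal F(\kappa)\to1$ as $\kappa\to\infty$. In particular, $H:=\norm{\mathcal F}_{L^\infty}$ is finite.

For $|\kappa|\le2R$, Lemma~\ref{entire} and \eqref{wkb1} give $|\bar\partial\mathcal F|\le C(R)$. For $|\kappa|\ge2R$,
\[
\bar\partial\mathcal F=e^{4\kappa^3t}(m-P)\Phi_2\,\bar\partial\chi_1,
\]
which is supported where $1\le(1+\xi^2)|\Re\kappa|\le2$. On this set $|\bar\partial\chi_1|\lesssim\xi^2$. Moreover,
\[
e^{-4\kappa^3t}\mathcal F(\kappa)-e^{4\kappa^3t}\mathcal F(-\kappa)=\big(\tilde m(\kappa)-\tilde m(-\kappa)\big)\Phi_2,
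\]
and $|\tilde m(\kappa)-\tilde m(-\kappa)|\ge|\kappa|$ by \eqref{wkb1}. So $|\Phi_2|\lesssim H/|\kappa|$ there, and
\begin{equation}\label{dbar}
|\bar\partial\mathcal F(\kappa)|\lesssim\xi^2\varrho(\kappa)H\qquad\text{for }|\kappa|\ge2R,
\end{equation}
with a constant independent of $R$.

We now use the Cauchy--Pompeiu formula
\begin{equation}\label{cp}
\mathcal F(\kappa)=1+\frac1\pi\int_\C\frac{\bar\partial\mathcal F(\zeta)}{\kappa-\zeta}\,dA(\zeta).
\end{equation}
Bound $|\kappa-\zeta|^{-1}$ by $|\Re(\kappa-\zeta)|^{-1/4}|\Im(\kappa-\zeta)|^{-3/4}$, use $\varrho(\zeta)\lesssim|\zeta|^{-1}$, and integrate in $\Re\zeta$ first. This gives
\[
H\le C(R)+CH\sup_{\xi_0}\int_{|\xi|\ge R}|\xi|^{-1/2}|\xi-\xi_0|^{-3/4}\,d\xi\le C(R)+CR^{-1/4}H .
\]
Fixing $R$ large, we obtain $H\lesssim1$. By \eqref{dbar} and \eqref{wkb2},
\[
\int|\bar\partial\mathcal F(\zeta)|\,(1+|\zeta|)^{k-1+\gamma}\,dA(\zeta)\lesssim1+\sum_{N\ \mathrm{dyadic}}N^{\gamma-1/2}\lesssim1 .
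\]
For real $\kappa$ with $|\kappa|\ge4R$, we have $|\kappa-\zeta|\gtrsim|\kappa|+|\zeta|$ on the support of $\bar\partial\mathcal F$. Expanding the kernel in \eqref{cp} therefore yields
\[
\mathcal F(\kappa)=1+\sum_{j=1}^kc_j\kappa^{-j}+O(|\kappa|^{-k-\gamma}),\qquad|c_j|\lesssim1 .
\]

By \eqref{Psi}, $p_\kappa(t,0)=p_\kappa(0,0)\mathcal F(\kappa)\mathcal F(-\kappa)$. By \eqref{wkb1},
\[
p_\kappa(0,0)=1-\frac{f(0)}{2\kappa^2}+O(\kappa^{-k-\gamma}).
\]
The odd powers of $\kappa$ cancel in the product. So $p_\kappa(t,0)=1+c\kappa^{-2}+O(\kappa^{-k-\gamma})$ with $|c|\lesssim1$. Since $u(t)$ is Schwartz, $c=-u(t,0)/2$. By translation invariance we conclude that
\[
\norm{u(t)}_{L^\infty}\lesssim1,\qquad \big\lVert p_\kappa(t)-1+\tfrac{1}{2\kappa^2}u(t)\big\rVert_{L^\infty}\lesssim\kappa^{-k-\gamma}.
\]

For bounded potentials, the Neumann series gives $p_\kappa=1-2R_0(2\kappa)u+O(\kappa^{-4})$ in $L^\infty$. Comparing the two expansions, we get
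\[
\norm{\partial^2R_0(2\kappa)u(t)}_{L^\infty}\lesssim\kappa^{-(k-2+\gamma)}
\]
for large $\kappa$. The symbol of $\partial^2R_0(2\kappa)$ is elliptic at frequencies comparable to $\kappa$. So the Littlewood--Paley piece of $u(t)$ at that frequency obeys the same bound, which is the required H\"older estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
Approximate $u(0)$ locally uniformly by Schwartz functions that are bounded in $H^k_{\uloc}$. By Proposition~\ref{reg} and \eqref{kdv}, the solutions are bounded and equicontinuous on $[-T,T]\times\R$. By Theorem~\ref{main} they converge to $u$, and so they converge locally uniformly. Thus $u$ is a continuous distributional solution that obeys the same H\"older bound. Uniqueness follows from \cite{CKV}.
\end{proof}

\section{$H^{-1}(\R)$ perturbations}\label{s:pert}

If $V$ and $V+q$ both solve KdV, then
\begin{equation}\label{qeq}
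\frac{d}{dt}q=-q'''+6qq'+6(Vq)' .
\end{equation}
We write $\norm{q}_{H^{-1}_K}^2=\int|\hat q(\xi)|^2(\xi^2+4K^2)^{-1}\,d\xi$.

\begin{prop}\label{compact}
Let $V_n$ and $V_n+q_n$ be Schwartz solutions of KdV. Suppose that
\begin{equation}\label{lip}
\sup_n\sup_{|t|\le T}\norm{V_n(t)}_{W^{1,\infty}}<\infty
\end{equation}
and that $\{q_n(0)\}$ is precompact in $H^{-1}(\R)$. Then $\{q_n(t):n\ge1,\ |t|\le T\}$ is precompact in $H^{-1}(\R)$.
\end{prop}

\begin{proof}
We drop the index $n$. Constants may depend on $T$ and on \eqref{lip}, but not on $n$ or $K$.

The operator $(\partial+2K)^{-1}$ is an isometry from $H^{-1}_K$ to $L^2$, and it maps $L^1$ to $L^2$ with norm $O(K^{-1/2})$. So if $\norm{q}_{H^{-1}_K}\le cK^{1/2}$ with $c$ small, the contraction mapping principle gives a solution $v=v_K$ of
\[
q=v'+2Kv+v^2,\qquad\norm{v}_{L^2}\sim\norm{q}_{H^{-1}_K},
\]
depending continuously on $q$. It equals $m_-(\cdot;K,q)-K$, and so it is Schwartz. As long as this smallness condition holds,
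\begin{equation}\label{veq}
\partial_tv=-v'''+(6Kv^2+2v^3)'+6Vv'+6(\partial+2K+2v)^{-1}\big[V'(2Kv+v^2)\big].
\end{equation}
To check this, apply $\partial+2K+2v$ to both sides. The first two terms on the right give $-q'''+6qq'$ by Miura's identity, and the last two give $6(Vq)'$. So \eqref{veq} is equivalent to \eqref{qeq}.

The kernel of $(\partial+2K+2v)^{-1}$ is $O(e^{-K(x-y)}1_{y<x})$. Let $\phi>0$ be a bounded weight with $|\phi'|+|\phi'''|\lesssim\phi$. By Young's inequality, for large $K$ the last term of \eqref{veq} has norm in $L^2(\phi\,dx)$ at most a multiple of
\[
\big(1+K^{-1/2}\norm{v}_{L^2}\big)\norm{v}_{L^2(\phi\,dx)}\lesssim\norm{v}_{L^2(\phi\,dx)}.
\]
Therefore
\begin{equation}\label{ven}
\Big|\frac{d}{dt}\int v_K^2\phi+\int\mathcal J_K\phi'\Big|\lesssim\int v_K^2\phi,\qquad \mathcal J_K:=3(v_K')^2+8Kv_K^3+3v_K^4 .
\end{equation}

Let $\delta_K=\sup_n\norm{q_n(0)}_{H^{-1}_K}$, which tends to zero as $K\to\infty$ by precompactness. Take $\phi\equiv1$. Gr\"onwall's inequality and a continuity argument show that there is $\kappa$ with
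\begin{equation}\label{equi}
\sup_{|t|\le T}\norm{q(t)}_{H^{-1}_K}\sim\sup_{|t|\le T}\norm{v_K(t)}_{L^2}\lesssim\delta_K\qquad\text{for all }K\ge\kappa .
\end{equation}
Thus the orbits are bounded and equicontinuous in $H^{-1}$. It remains to prove that they are tight. From now on constants may depend on $\kappa$.

Let $\ell=K^2$, and let $\omega$ be any translate of $\omega_\ell$. Taking $\phi'=\omega$ in \eqref{ven} gives $\iint\mathcal J_K\omega\lesssim\delta_K^2$. Since $q^2\lesssim\mathcal J_K+CK^2v_K^2$ and $\omega\le K^{-2}$, we deduce that
\[
\int_{-T}^T\!\int q^2\omega\,dx\,dt\lesssim\delta_K^2 .
\]
At the fixed energy $\kappa$,
\[
\int\big((v_\kappa')^2+v_\kappa^4\big)\omega=\int(q-2\kappa v_\kappa)^2\omega+\tfrac23\int v_\kappa^3\omega' .
\]
The last term is at most $\frac12\int v_\kappa^4\omega+C\int v_\kappa^2\omega$. Hence $\iint|\mathcal J_\kappa|\omega\lesssim\delta_K^2+K^{-2}$.

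Now apply \eqref{ven} at energy $\kappa$ with $\phi(x)=\Omega_\ell(x-\ell^2)+\Omega_\ell(-x-\ell^2)$. By Gr\"onwall's inequality,
\[
\sup_{|t|\le T}\int_{|x|\ge\ell^2}v_\kappa(t)^2\,dx\lesssim\int v_\kappa(0)^2\phi\,dx+\delta_K^2+K^{-2}.
\]
As $K\to\infty$, the weight $\phi\le2$ tends to zero locally uniformly. The functions $v_\kappa(0)$ form a precompact subset of $L^2$. So the right side tends to zero uniformly in $n$. It follows that $q=v_\kappa'+2\kappa v_\kappa+v_\kappa^2$ is tight in $H^{-1}$. Together with \eqref{equi}, this proves precompactness.
\end{proof}

\begin{prop}\label{criterion}
Suppose that for each $T>0$ there are Schwartz solutions $V_n$ that satisfy \eqref{lip}, with $V_n(0)\to V(0)$ locally uniformly. Then the conclusion of Theorem~\ref{pert} holds for $V(0)$.
\end{prop}

\begin{proof}
By \eqref{lip}, the equation, and Theorem~\ref{main}, $V_n\to V$ locally uniformly on $[-T,T]\times\R$. Choose Schwartz functions $q_n(0)\to q(0)$ in $H^{-1}$. Let $u_n=V_n+q_n$ be the solution with data $V_n(0)+q_n(0)$. These data converge boundedly in $Y^0$, so Theorem~\ref{main} applies. Let $p$ be the limit in part (ii), for a large $\kappa$.

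Suppose that $n_j\to\infty$, $t_j\to t$, and $q_{n_j}(t_j)\to f$ in $H^{-1}$. Then $u_{n_j}(t_j)\to V(t)+f$ boundedly in $Y^0$, with a bound that is uniform by Proposition~\ref{compact}. By Lemma~\ref{data} we may pass to the limit in \eqref{recover}. With $h=\log p(t,\cdot)$, this gives
\[
V(t)+f=\tfrac12h''+\tfrac14(h')^2+\kappa^2(e^{-2h}-1).
\]
So $f$ depends only on $t$. Together with Proposition~\ref{compact}, this shows that $q_n$ is Cauchy in $C([-T,T];H^{-1}(\R))$. Its limit is $q=u-V$.

The same argument applies to any subsequence of $V_n$ and any Schwartz sequence converging to $q(0)$. The diagonal argument from the proof of Theorem~\ref{main} then shows that $q(0)\mapsto q$ is continuous from $H^{-1}$ to $C([-T,T];H^{-1})$. This implies joint continuity.
\end{proof}

If $V(0)\in H^3_{\uloc}$, we obtain such solutions $V_n$ by cutting off and mollifying $V(0)$ and applying Proposition~\ref{reg} with $k=3$. This proves the first case of Theorem~\ref{pert}.

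\section{Example: periodic waves}\label{s:per}

Let $V(0)\in H^s(\R/\Z)$ with $s>\frac32$, and fix $T>0$. We verify the hypothesis of Proposition~\ref{criterion}, which will complete the proof of Theorem~\ref{pert}.

Choose smooth periodic functions $f_j\to V(0)$ in $H^s(\R/\Z)$. The set
\[
\{\lambda f_j(\cdot+y):0\le\lambda\le1,\ y\in\R,\ j\ge1\}
\]
is precompact in $H^s(\R/\Z)$. By Bourgain's theorem \cite{Bourgain}, the periodic KdV flow is global and continuous in this space. So the periodic solutions with these data satisfy $|u|+|u'|\le\Lambda$ for $|t|\le T$, for some constant $\Lambda$.

Let $\chi\in C_c^\infty(\R;[0,1])$ equal $1$ near the origin. Let $V_{j,n}$ be the Schwartz solution with data $\chi(x/n)f_j(x)$. For fixed $j$, Proposition~\ref{reg} bounds $V_{j,n}(t)$ in $C_b^{5/4}$, uniformly in $n$ and $|t|\le T$. Given any points $x_n$, a subsequence of $V_{j,n}(t,x_n+\cdot)$ therefore converges in $C^1_{\loc}$, uniformly in $t$. The limit is a bounded solution with data of the form $\lambda f_j(\cdot+y)$. By \cite{CKV} it is the periodic solution with these data. Hence
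\[
\limsup_{n\to\infty}\ \sup_{|t|\le T,\ x\in\R}\big(|V_{j,n}|+|V_{j,n}'|\big)\le\Lambda .
\]
The sequence $V_{j,n(j)}$ has the required properties if $n(j)$ grows fast enough.

\section{Example: concentration at the endpoint}\label{s:sharp}

We prove Theorem~\ref{sharp} by running a dispersing wave backward and rescaling it. Let $w$ be the Schwartz solution of the defocusing mKdV equation
\[
\partial_tw=-w'''+6w^2w'
\]
with nonzero data $w(0)=\phi\in C_c^\infty(\R)$. If $\phi$ is small enough, then \cite[Theorem~1.1]{HG}, after a rescaling and a time reversal, gives for $|t|\ge1$
\begin{equation}\label{decay}
|w|\lesssim|t|^{-1/3}\big(1+|t|^{-1/3}|x|\big)^{-1/4},\qquad |w'|\lesssim|t|^{-2/3}\big(1+|t|^{-1/3}|x|\big)^{1/4}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $w_n(t,x)=nw(n^3(t-1),nx)$. By Miura's identity, $u_n=w_n'+w_n^2$ is a Schwartz solution of KdV. By \eqref{decay},
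\[
|w_n(0,x)|\lesssim(1+|x|)^{-1/4},\qquad|w_n'(0,x)|\lesssim(1+|x|)^{1/4}.
\]
Interpolating on each unit interval shows that $w_n(0)$ is bounded in $H^{1/2}_{\uloc}\cap L^\infty$. So $u_n(0)$ is bounded in $H^{-1/2}_{\uloc}$. After passing to a subsequence, it converges in $H^{-1}_{\loc}$.

At time $1$ we have $w_n(x)=n\phi(nx)$. Fix $\kappa>0$, and set $W=\int_{-\infty}^xw_n$, so that $|W|\le\norm{\phi}_{L^1}$. By \eqref{ric}, the function $d=(m_--w_n)e^{2W}$ solves
\[
d'=\kappa^2e^{2W}-d^2e^{-2W},\qquad d(-\infty)=\kappa .
\]
Hence $0<d\le\kappa e^{2\norm{\phi}_{L^1}}$. Thus $0<m_--w_n\lesssim\kappa$, and by reflection $0<w_n-m_+\lesssim\kappa$. It follows that $p=2\kappa/(m_--m_+)\gtrsim1$ and $h'=2w_n+O(\kappa)$, uniformly in $n$. Therefore
\[
h(y/n)-h(0)\to2\int_0^y\phi\qquad\text{as }n\to\infty .
\]
The right side is nonzero for some $y$. So no subsequence of $p(\cdot;\kappa,u_n(1))$ converges uniformly near the origin.
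\end{proof}

\begin{thebibliography}{99}

\bibitem{Bennewitz} C. Bennewitz, \emph{A proof of the local Borg--Marchenko theorem}, Comm. Math. Phys. 218 (2001), 131--132.

\bibitem{BDGL} I. Binder, D. Damanik, M. Goldstein, and M. Luki\'c, \emph{Almost periodicity in time of solutions of the KdV equation}, Duke Math. J. 167 (2018), 2633--2678.

\bibitem{BS} J. L. Bona and R. Smith, \emph{The initial-value problem for the Korteweg--de Vries equation}, Philos. Trans. Roy. Soc. London Ser. A 278 (1975), 555--601.

\bibitem{Bourgain} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. II}, Geom. Funct. Anal. 3 (1993), 209--262.

\bibitem{BK} T. Buckmaster and H. Koch, \emph{The Korteweg--de Vries equation at $H^{-1}$ regularity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015), 1071--1098.

\bibitem{CKV} A. Chapouto, R. Killip, and M. Vi\c{s}an, \emph{Bounded solutions of KdV: uniqueness and the loss of almost periodicity}, Duke Math. J. 173 (2024); arXiv:2209.07501.

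\bibitem{DG} D. Damanik and M. Goldstein, \emph{On the existence and uniqueness of global solutions for the KdV equation with quasi-periodic initial data}, J. Amer. Math. Soc. 29 (2016), 825--856.

\bibitem{HG} B. Harrop-Griffiths, \emph{Long time behavior of solutions to the mKdV}, Comm. Partial Differential Equations 41 (2016); arXiv:1407.1406.

\bibitem{HKV} B. Harrop-Griffiths, R. Killip, and M. Vi\c{s}an, \emph{Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$}, Forum Math. Pi 12 (2024).

\bibitem{KT} T. Kappeler and P. Topalov, \emph{Global wellposedness of KdV in $H^{-1}(\mathbb T,\R)$}, Duke Math. J. 135 (2006), 327--360.

\bibitem{KMV} R. Killip, J. Murphy, and M. Vi\c{s}an, \emph{Invariance of white noise for KdV on the line}, Invent. Math. 222 (2020), 203--282.

\bibitem{KV} R. Killip and M. Vi\c{s}an, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019), 249--305.

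\bibitem{Klaus} F. Klaus, \emph{Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\R)$}, arXiv:2609.29147.

\bibitem{KKZ} X. Kong, S. Kotani, and S. Zhang, \emph{Global flows for the KdV hierarchy with initial conditions having no restriction on Schr\"odinger spectra}, arXiv:2611.29422.

\bibitem{Kotani} S. Kotani, \emph{Construction of KdV flow: a unified approach}, arXiv:2107.05428.

\bibitem{Laurens} T. Laurens, \emph{Global well-posedness for $H^{-1}(\R)$ perturbations of KdV with exotic spatial asymptotics}, arXiv:2104.11346.

\bibitem{Tide} T. Laurens, \emph{KdV on an incoming tide}, arXiv:2104.11748.

\bibitem{MM} K. T.-R. McLaughlin and P. D. Miller, \emph{The $\bar\partial$ steepest descent method and the asymptotic behavior of polynomials orthogonal on the unit circle with fixed and exponentially varying nonanalytic weights}, Int. Math. Res. Pap. (2006).

\bibitem{Ouyang} Z. Ouyang, \emph{Unconditional uniqueness of KdV and mKdV Green solutions at low regularity}, arXiv:2611.09885.

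\bibitem{Palacios} J. M. Palacios, \emph{Local well-posedness for the gKdV equation on the background of a bounded function}, arXiv:2104.15126.

\bibitem{Schippa} R. Schippa, \emph{Low-regularity well-posedness for dispersive equations with derivative nonlinearity and quasi-periodic initial data}, arXiv:2608.09470.

\bibitem{Tsugawa} K. Tsugawa, \emph{Local well-posedness of the KdV equation with quasi-periodic initial data}, SIAM J. Math. Anal. 44 (2012), 3412--3428.

\end{thebibliography}

\end{document}
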